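\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\define}[1]{\textbf{#1}}
\newcommand{\rr}{\mathsf{r}}
\newcommand{\uu}{\mathsf{u}}

\title{Partially mixing interval exchange transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct, for every $\kappa<1$, an interval exchange transformation that is $\kappa$-mixing.
Partial mixing already occurs for exchanges of four intervals, and four is the smallest number possible.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Cut $[0,1)$ into half-open intervals of positive lengths $\lambda_1,\dots,\lambda_d$ and let $\pi$ be a permutation of $\{1,\dots,d\}$.
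Translating the $i$th interval into position $\pi(i)$, for each $i$, gives a bijection $T$ of $[0,1)$ called an \define{interval exchange transformation}.
It preserves Lebesgue measure $\mu$, and by a theorem of Katok~\cite{Kat80} it is not mixing.

How close to mixing can $T$ be?
Say that $T$ is \define{$\kappa$-mixing} if
\begin{equation}
\label{eqn:kappaMixing}
\liminf_{n\to\infty} \mu(U\cap T^{-n}U') \ge \kappa\,\mu(U)\mu(U')
\end{equation}
for all measurable sets $U,U'$.
It is \define{partially mixing}~\cite{FO71} if this holds for some $\kappa>0$, and \define{lightly mixing} (see \cite{FK91}) if the left-hand side is positive whenever $\mu(U)\mu(U')>0$.
In the list mixing, partial mixing, light mixing, mild mixing, weak mixing, each property implies the next.
Light mixing also implies topological mixing.

The weaker properties are known to occur.
Weak mixing is typical for irreducible permutations other than rotations, by work of Avila and Forni~\cite{AF07}.
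Mild mixing is not typical, because of Veech's rigidity theorem~\cite{Vee84}, but there are examples on three intervals due to del Junco~\cite{dJ83} and to Ferenczi, Holton and Zamboni~\cite{FHZ05}, and Robertson~\cite{Rob19} proved it for all linearly recurrent exchanges of type W.
Topologically mixing examples were found by Chaika~\cite{Cha09} and by Chaika and Fickenscher~\cite{CF15}.
As far as we know, no interval exchange transformation has previously been shown to be even lightly mixing.
We show that Katok's theorem cannot be extended to any degree of partial mixing.

\begin{theorem}
\label{thm:mainTheorem}
\leavevmode
\begin{enumerate}
\item For every $\kappa<1$ there is a $\kappa$-mixing interval exchange transformation.
\item There is a partially mixing exchange of four intervals. Its permutation is the one that reverses their order.
\end{enumerate}
\end{theorem}

Both parts are sharp.
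Katok's theorem excludes $\kappa=1$.
Boshernitzan and Chaika~\cite{BC13} proved that no exchange of three intervals is topologically mixing, so none is lightly mixing.
(See Berk~\cite{Ber26} for recent work relating three-interval exchanges to lightly mixing systems.)
We do not determine which other permutations admit partially mixing examples.

Our starting point is the key idea of \cite{Rob19}.
There one compares neighbouring towers around a loop of discontinuities, and finds that a function almost invariant under $T^n$ is almost invariant under a fixed shift, the same for all $n$.
We use towers whose heights differ by constants, called residues, that stay fixed over an arbitrarily long range of scales.
Proposition~\ref{prop:contrast} is a quantitative form of Robertson's argument for such towers: if a colouring of the orbits is changed substantially by shifts of the size of the residues, then it is changed substantially by every larger shift in the range.
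Hubert and Skripchenko~\cite{HS26} have a criterion for non-rigidity of substitutions in a similar spirit.

The new step is to turn this absence of rigidity into mixing.
We colour long periodic stretches of an orbit according to their period.
Where $T^n$ carries a stretch of one colour onto a stretch of another, the two periods drift past each other and the points $x$ and $T^nx$ are nearly independent.
So the proportion of points whose colour is changed by $T^n$ is a lower bound for $\kappa$.
To make the independence exact in the limit we repeatedly pass to a new family of towers, with new and much larger residues, and recolour.

Several ingredients are borrowed.
Towers whose heights differ by a constant go back to Katok and Stepin~\cite{KS67}.
Long periodic stretches with different periods are the source of topological mixing in \cite{Cha09}.
The moves we use are the Dehn twists of Penner's construction~\cite{Pen88}, and the random word in Section~\ref{sec:grids} plays the part of Ornstein's random spacers~\cite{Orn72}.

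Section~\ref{sec:twists} describes our interval exchanges and Section~\ref{sec:residues} introduces residues.
Section~\ref{sec:contrast} contains the non-rigidity estimate.
In Section~\ref{sec:grids} we give the combinatorial data for the two parts of Theorem~\ref{thm:mainTheorem}, which is proved in Section~\ref{sec:proof}.

\section{Twists}
\label{sec:twists}

A \define{grid} is a finite set $V$ with two permutations $\rr,\uu$ that together act transitively.
View it as a directed graph with a horizontal edge $v\to\rr v$ and a vertical edge $v\to\uu v$ for each $v$.
The cycles of $\rr$ are the \define{rows}, those of $\uu$ are the \define{columns}, and both are called \define{curves}.

Give each curve a non-negative weight.
Write $a_v$ and $b_v$ for the weights of the row and the column through $v$, and put $I_v=\{v\}\times[0,a_v+b_v)$.
The formula
\[
F(v,x)=
\begin{cases}
(\uu v,\ x+a_{\uu v}) & x<b_v\\
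(\rr v,\ x-b_v) & x\ge b_v
\end{cases}
\]
defines a bijective piecewise translation of the union of the $I_v$.
Each edge corresponds to one of the translated intervals, so each orbit traces a path in the graph.

\begin{lemma}
\label{lem:twist}
Let $\gamma$ be a curve and let $\Sigma$ be the sum, over the vertices of $\gamma$, of the weight of the other curve through that vertex.
Suppose $\gamma$ has weight at least $\Sigma$, and let $F'$ be the map obtained on reducing this weight by $\Sigma$.
Then $F'$ is the first return map of $F$ to a set that meets every orbit and consists of one subinterval of each $I_v$.
Traversing an edge under $F'$ means traversing the same edge under $F$, followed by one circuit of $\gamma$ if the edge ends on $\gamma$ and does not belong to $\gamma$.
\end{lemma}
\begin{proof}
Suppose $\gamma$ is a row, with weight $a$ and $m$ vertices.
For each $v$ on $\gamma$ shorten $I_v$ to $\{v\}\times[0,a-\Sigma+b_v)$.
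The edges of $\gamma$ take what is left of their intervals into $[0,a-\Sigma)$, just as $F'$ does.
A vertical edge ending on $\gamma$ arrives at a point $(v_0,x)$ with $a\le x<a+b_{v_0}$.
If $v_0,\dots,v_{m-1}$ are the vertices of $\gamma$ in order then
\[
x-b_{v_0}-\cdots-b_{v_{i-1}}\ge a-\Sigma+b_{v_i}
\]
for $0\le i<m$.
So the point goes once around $\gamma$ inside the removed set and reaches $(v_0,x-\Sigma)$, as $F'$ prescribes.
These excursions have total measure $m\Sigma$ and therefore fill the removed set.
For a column one removes $[0,\Sigma)$ from each $I_v$ on $\gamma$ and argues symmetrically.
\end{proof}

Call the passage from $F$ to $F'$ a \define{twist} along $\gamma$.
Fix a sequence of curves in which every curve occurs infinitely often.
The weights for which the first $m$ twists can be performed form a non-zero closed cone.
These cones decrease with $m$, so some non-zero weights allow all the twists.
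Such weights stay positive throughout.
Indeed, if a curve has weight zero then at its next twist so does every curve meeting it, and by transitivity all weights eventually vanish, which is impossible as twists are invertible linear maps.

Let $Y$ be a non-empty union of some of the $I_v$.
Lay these intervals end to end and rescale them to fill $[0,1)$.
The first return map $T$ of $F$ to $Y$ is then an interval exchange transformation.

After any number of twists, each edge is the base of a tower of intervals for $F$.
Call the intervals of these towers that lie in $Y$ the \define{floors}.
They partition $Y$, and each twist refines the partition.
The \define{word} of an edge is the list of its floors in order, and the word of a path is the concatenation of the words of its edges.
The length of a word $C$ is written $|C|$.
At every moment, each orbit of $T$ spells the word of a bi-infinite path.
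The words of all edges become arbitrarily long, so the diameters of the floors tend to zero.

A function that is constant on the floors at some moment can be evaluated along all later words.
The resulting sequences of values depend only on the twists made so far.
We may therefore choose the twists inductively, before the weights are known.

\section{Residues}
\label{sec:residues}

Fix $K\ge2$ and put
\[
P=20K^2,\qquad \tau=1-\tfrac1K.
\]
A \define{star} consists of a row $A_*$ with $K$ vertices, and distinct columns $B_1,\dots,B_K$ passing through those vertices in cyclic order.
We use the same name, and all that follows applies, when rows and columns are interchanged.
A \define{step} consists of $P$ twists along each $B_j$ followed by one twist along $A_*$.

After $k$ steps let $C_j^k$ be the word of the circuit of $B_j$ that starts on $A_*$, and let $E_j^k$ be the word of the edge of $A_*$ from $B_j$ to $B_{j+1}$.
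Indices are taken modulo $K$.
By Lemma~\ref{lem:twist}
\begin{equation}
\label{eqn:recursion}
E_j^{k+1}=E_j^k\,(C_{j+1}^k)^P,
\qquad
C_j^{k+1}=C_j^k\,E_j^{k+1}E_{j+1}^{k+1}\cdots E_{j-1}^{k+1}.
\end{equation}
Put $\ell_k=|E_1^k|+\cdots+|E_K^k|$ and $h_k=\min_j|C_j^k|$.
A step lengthens all the words $C_j^k$ by the same amount, so
\begin{equation}
\label{eqn:heights}
|C_j^k|=h_k+c_j,\qquad
\ell_{k+1}=\ell_k+P\sum_j|C_j^k|,\qquad
h_{k+1}=h_k+\ell_{k+1}
\end{equation}
with $c_j\ge0$ independent of $k$.
The $c_j$ are the \define{residues}, and we write $c$ for the largest.
The star is \define{coprime} if $\ell_k,|C_1^k|,\dots,|C_K^k|$ have greatest common divisor $1$.
Twists along the curves of the star preserve this property.

\begin{lemma}
\label{lem:oneBad}
Suppose that $|c_i-c_j|\ge2\delta>0$ for all $i\ne j$, and that $4Qc\le h_k$ for a positive integer $Q$.
If $\delta\le n\le Qh_k$ then, for all but at most one $j$, the distance from $n$ to every multiple of $|C_j^k|$ is at least $\delta$.
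\end{lemma}
\begin{proof}
Write $n=qh_k+r$ with $|r|\le h_k/2$ and $0\le q\le Q$.
Then $n$ is congruent to $r-qc_j$ modulo $|C_j^k|$.
As $|r-qc_j|\le3h_k/4$ and $\delta\le h_k/4$, only the multiple $0$ can be within distance less than $\delta$ of $r-qc_j$.
If $q=0$ then $r=n\ge\delta$.
Otherwise the numbers $r-qc_j$ are $2\delta$-separated, and at most one lies in $(-\delta,\delta)$.
\end{proof}

The next lemma says that periodic words with different residues are nearly independent, however they are aligned.

\begin{lemma}
\label{lem:independence}
Suppose the star is coprime, and let $f,f'$ be indicator functions of unions of the floors present before the first step.
There are numbers $\bar f,\bar f'\in[0,1]$ with the following property.
For every $\epsilon>0$ there is $M$ such that, for all large $N$:
\begin{enumerate}
\item the means of $f$ and $f'$ along each $C_j^N$ are within $\epsilon$ of $\bar f$ and $\bar f'$;
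\item if $c_i\ne c_j$, and $\omega,\omega'$ are segments of the same length $m$ in the periodic extensions of $C_i^N$ and $C_j^N$, then
\[
\Big|\sum_{t}f(\omega_t)f'(\omega'_t)-m\bar f\bar f'\Big|\le2\epsilon m+2Mh_N.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal{W}_k$ consist of the $2K$ words $C_j^k,E_j^k$.
By \eqref{eqn:recursion} each word of $\mathcal{W}_{k+2}$ is a concatenation of words of $\mathcal{W}_k$ in which $C_j^kC_j^k$ occurs for every $j$.
By \eqref{eqn:heights} there is $\beta>0$ such that, for large $k$, each $C_j^k$ is at least $\beta$ times as long as any word of $\mathcal{W}_{k+2}$.

The means of $f$ along the words of $\mathcal{W}_{k+2}$ are thus convex combinations of its means along those of $\mathcal{W}_k$, all giving weight at least $\beta$ to $C_1^k$.
So they converge to a common limit $\bar f$.
The same goes for $f'$, and (1) follows.

Let $\zeta\ne1$ be a root of unity, and let $e_k$ be the maximum of $|\omega|^{-1}\big|\sum_t\zeta^tf'(\omega_t)\big|$ over $\omega\in\mathcal{W}_k$.
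For large $k$ this sequence is non-increasing, and the occurrence of $C_j^kC_j^k$ gives
\[
e_{k+2}\le\Big(1-\beta\big(2-\big|1+\zeta^{|C_j^k|}\big|\big)\Big)e_k
\]
for every $j$.
If the order of $\zeta$ divided all $|C_j^k|$ and all $|C_j^{k+1}|$ it would divide $\ell_{k+1}$, contrary to coprimality.
Hence $e_k\to0$.

For $N\ge k$ the periodic extension $\omega'$ of $C_j^N$ is a concatenation of words of $\mathcal{W}_k$.
For $\Delta\ge1$ we have
\[
\frac1M\sum_{a=0}^{M-1}f'(\omega'_{t+a\Delta})
=\sum_{\zeta^\Delta=1}\frac1{M\Delta}\sum_{u=0}^{M\Delta-1}\zeta^uf'(\omega'_{t+u}).
\]
Choose first $k$ and then $M$ large.
The left-hand side is then within $\epsilon$ of $\bar f'$ for all $t$, all $N\ge k$ and all $1\le\Delta\le c$.
Reversing the progression gives the same for $-c\le\Delta\le-1$.

To prove (2), cut $\omega$ into pieces of $M$ periods and a remainder shorter than $M|C_i^N|\le2Mh_N$.
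Fix a position in the first period of a piece and advance it by $|C_i^N|$ at a time.
The value of $f$ does not change, while the position in $C_j^N$ advances by $c_i-c_j$.
So $f'$ averages to within $\epsilon$ of $\bar f'$ over these $M$ positions.
Summing over the first period and using (1) finishes the proof.
\end{proof}

\section{Contrast}
\label{sec:contrast}

Suppose each floor present before the first step has been given a colour.
The \define{contrast} $D_C(n)$ of a word $C$ at shift $n$ is the proportion of $t\in\mathbb{Z}/|C|\mathbb{Z}$ such that positions $t$ and $t+n$ have different colours.
It is an even function of $n$ with period $|C|$.
Put
\[
\bar D_k(n)=\frac1K\sum_jD_{C_j^k}(n),
\qquad
\Phi(x)=1-\sqrt{1-\tau x}.
\]
Note that $0<\Phi(x)\le x$ for $0<x\le1$.

\begin{lemma}
\label{lem:averaging}
Let $r_1,\dots,r_K$ be integers with $D_C(r_a-r_b)\ge x$ for all $a\ne b$, and assign a colour $y(t)$ to each $t\in\mathbb{Z}/|C|\mathbb{Z}$.
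For at least a proportion $\Phi(x)$ of the pairs $(t,a)$, position $t+r_a$ of $C$ does not have colour $y(t)$.
\end{lemma}
\begin{proof}
Let $m(t)$ be the proportion of $a$ for which position $t+r_a$ has colour $y(t)$.
Then $m(t)^2$ is at most the proportion of pairs $(a,b)$ for which $t+r_a$ and $t+r_b$ have the same colour.
So the mean of $m^2$ is at most $\frac1K+\tau(1-x)=1-\tau x$.
Now apply the Cauchy--Schwarz inequality.
\end{proof}

Let $l>k$.
By \eqref{eqn:recursion} each $C_j^l$, read cyclically, consists of \define{blocks} separated by single words $E_i^k$.
A block of type $i$ is $(C_i^k)^P$ or $(C_i^k)^{P+1}$, and the types of successive blocks increase by one modulo $K$.
In particular every type occurs equally often.

\begin{lemma}
\label{lem:blocks}
Let $l>k$, let $C$ be one of the words $C_j^l$, and write $h=h_k$.
Suppose $Pc\le h$ and $\ell_k\le h$.
\begin{enumerate}
\item If $|n|\le h$ then $D_C(n)\ge\tau\bar D_k(n)$.
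\item Suppose the residues are distinct, and every $C_i^k$ has contrast at least $x$ at the shifts $a(c_j-c_{j'})$ with $j\ne j'$ and $0<a<K$.
For each integer $r$ with $|r|\le h_{k+1}/2+h$ there are $\theta,\theta'\ge0$, not depending on $C$, such that $\theta+\theta'\ge\tau$ and
\[
D_C(n)\ge\theta\bar D_k(n)+\theta'\Phi(x)
\]
whenever $|n-r|\le h$.
If $|r|>Ph$ then $\theta=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $n,r\ge0$, and we work in the periodic extension of $C$.
Each $C_i^k$ has length at most $2h$.
Each block has length between $Ph$ and $(P+3)h$, and the gaps between blocks have length at most $h$.
So $|C|$ is at most $(P+4)h$ times the number of blocks in $C$.
We count, for one block, the positions $t$ in it at which $t$ and $t+n$ have different colours.

First take the $t$ for which $t+n$ is in the same block, of type $i$ say.
They contain whole periods of $C_i^k$ of total length at least $Ph-n-2h$, and on these the colours differ with frequency $D_{C_i^k}(n)$.
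This proves (1), since $(P-3)/(P+4)\ge\tau$.

Next take an interval of $t$ for which $t+n$ is in a single block of another type.
Let $h'>h''$ be the periods of the two blocks.
Cut the interval into pieces of length $Kh'$, discarding fewer than $2Kh$ positions.
In one piece consider the positions $t+ah'$, where $0\le a<K$ and $t$ runs over the first $h''$ positions of the piece.
As $a$ varies the block of period $h'$ shows a constant colour, while the position in the other period advances by $h'-h''$ each time.
By Lemma~\ref{lem:averaging} the colours differ at a proportion at least $\Phi(x)$ of these positions.
As $h''/h'\ge1-1/P$, they differ on a proportion at least $(1-1/P)\Phi(x)$ of the piece.

Suppose $r\le Ph$.
The whole periods of the first kind have total length at least $Ph-r-3h$.
The $t$ for which $t+n$ lies in the next block form an interval of length at least $r-2h$, so the pieces of the second kind have total length at least $r-(2K+2)h$.
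Thus we can take
\[
\theta=\frac{\max\{Ph-r-3h,0\}}{(P+4)h},
\qquad
\theta'=\Big(1-\frac1P\Big)\frac{\max\{r-(2K+2)h,0\}}{(P+4)h}.
\]

Suppose $r>Ph$.
From \eqref{eqn:heights} we get $h_{k+1}\le(KP+K+2)h$, so
\[
(P-1)h\le n\le(K-1)Ph+(K+2)h.
\]
The translate of our block by $n$ meets the block itself in at most $4h$ positions.
It meets the next block of the same type in at most $(K+5)h$ positions, and the gaps in at most $2h$.
The rest of it lies in at most three blocks of other types.
So the pieces of the second kind have total length at least $Ph-(7K+11)h\ge(P-13K)h$, and we can take $\theta=0$ and $\theta'=(1-1/P)(P-13K)/(P+4)$.

In both cases $\theta+\theta'\ge1-(13K+5)/P\ge\tau$.
\end{proof}

Iterating Lemma~\ref{lem:blocks} would lose a factor at every step.
The residues let us avoid this: the same shift acts on the $K$ words $C_j^k$ with offsets that differ by bounded multiples of the residues, and few of these offsets can preserve colours at once.

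\begin{proposition}
\label{prop:contrast}
Let $\delta>0$ and $0<\kappa_1\le1$.
Suppose that for some $k_0$:
\begin{enumerate}
\item $|c_i-c_j|\ge2\delta$ for all $i\ne j$;
\item $4Pc\le h_{k_0}$ and $\ell_{k_0}\le h_{k_0}$;
\item each $C_j^{k_0}$ has contrast at least $\kappa_1$ at all shifts $n$ with $\delta\le n\le|C_j^{k_0}|/2$.
\end{enumerate}
Then every $C_j^l$ with $l\ge k_0$ has contrast at least
\begin{equation}
\label{eqn:kappaTwo}
\kappa_2=\tau^2\Phi(\tau\kappa_1)
\end{equation}
at all shifts $n$ with $\delta\le n\le|C_j^l|/2$.
\end{proposition}
\begin{proof}
Put $x=\tau\kappa_1$, so that $\kappa_2\le x\le\kappa_1$.
The inequalities $Pc\le h_k$ and $\ell_k\le h_k$ hold for all $k\ge k_0$.
Lemma~\ref{lem:blocks}(1), applied with $k=k_0$, shows that
\begin{equation}
\label{eqn:shortShifts}
D_{C_j^l}(n)\ge x\qquad\text{for all }j,\text{ all }l\ge k_0\text{ and }\delta\le|n|\le h_{k_0}/2.
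\end{equation}
This covers the shifts $a(c_i-c_j)$ with $i\ne j$ and $1\le a\le P$.
In particular Lemma~\ref{lem:blocks}(2) applies for every $k\ge k_0$.

We claim that
\begin{equation}
\label{eqn:averageContrast}
\bar D_k(n)\ge\tau\Phi(x)\qquad\text{for }k\ge k_0\text{ and }h_k/2<n\le Ph_k.
\end{equation}
For $k=k_0$, Lemma~\ref{lem:oneBad} and hypothesis (3) give $\bar D_k(n)\ge\tau\kappa_1$, which is enough.
For $k>k_0$ write $n=qh_k+r$ with $|r|\le h_k/2$ and $1\le q\le P$.
The contrast of $C_j^k$ at $n$ equals its contrast at $r-qc_j$, and $qc_j\le h_{k-1}$.
So Lemma~\ref{lem:blocks}(2), with $k-1$ in place of $k$, gives the same $\theta,\theta'$ for all $j$, and
\[
\bar D_k(n)\ge\theta\,\frac1K\sum_i\frac1K\sum_jD_{C_i^{k-1}}(r-qc_j)+\theta'\Phi(x).
\]
By \eqref{eqn:shortShifts} and Lemma~\ref{lem:averaging}, the inner average over $j$ is at least $\Phi(x)$ for each $i$.
This proves \eqref{eqn:averageContrast}.

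It remains to treat $l>k_0$ and $h_{k_0}/2<n\le|C_j^l|/2$.
Let $k<l$ be maximal with $h_k/2<n$.
Then $n\le h_{k+1}/2+h_k$, so we can apply Lemma~\ref{lem:blocks}(2) with $r=n$.
Either $\theta=0$ or \eqref{eqn:averageContrast} applies, and in both cases $D_{C_j^l}(n)\ge\tau^2\Phi(x)$.
\end{proof}

\section{Two grids}
\label{sec:grids}

We use grids whose rows are $A_*,A_1,\dots,A_K$ and whose columns are $B_*,B_1,\dots,B_K$, allowing $A_*=A_1$ and $B_*=B_1$.
We require that $(A_*;B_1,\dots,B_K)$ and $(B_*;A_1,\dots,A_K)$ be stars, that every $A_i$ meet some $B_j$, and that every $B_j$ meet some $A_i$.

A \define{stage} with parameters $N,p\ge1$ in the first star consists of $N$ steps followed by $p$ twists along each of $B_1,\dots,B_K$.
A stage in the second star is defined symmetrically.
Our sequences of twists will consist of stages in the two stars alternately.

Go once around $A_i$, starting on $B_*$, and write down the letter $j\in\{1,\dots,K\}$ whenever an edge ends on $B_j$.
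Call the resulting word $W_i$.
We require that interchanging rows and columns gives the same words.
Define the \define{model words} $W_i^k$ by the recursion \eqref{eqn:recursion}, starting from $C_i^0=W_i$ and empty $E_i^0$.
Regard their letters as colours, and extend their contrast to real shifts by linear interpolation.
This is the same as treating each letter as an interval of length one.

Such a grid, together with a choice of $Y$, is \define{admissible with constant $\kappa_1>0$} if there are $k_0\ge0$ and $0<\rho\le1$ such that the following hold.
\begin{itemize}
\item[(A1)] The lengths of the $W_i$ differ pairwise by more than $2\rho$, and each $W_i^{k_0}$ is more than $4P$ times as long as the largest of these differences.
\item[(A2)] Each $W_i^{k_0}$ has contrast greater than $\kappa_1$ on the interval $[\rho,|W_i^{k_0}|-\rho]$.
\item[(A3)] There is a condition on the lengths of the words of the curves that holds initially and implies that the star about to be used is coprime.
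If it holds at the start of a stage then, for arbitrarily large $N$, there is $p\in[\sqrt{h_N},2\sqrt{h_N}]$ for which it holds at the start of the next.
\end{itemize}

\begin{proposition}
\label{prop:largeGrid}
For every $K\ge4$ not divisible by $3$ there is a grid that is admissible with constant $1-2/K$.
\end{proposition}
\begin{proof}
Let $m$ be large, and choose a word $Z$ of length $Km$ over $\{1,\dots,K\}$ uniformly at random.
For fixed $r\ge1$ the events $Z_t=Z_{t+r}$ are independent, each with probability $1/K$.
By Hoeffding's inequality and a union bound we can choose $Z$ so that each letter occurs $m+O(m^{2/3})$ times and, for every $1\le r<Km$, at most $(Km-r)/K+O(m^{2/3})$ of these events occur.
Here the implied constants depend only on $K$.
After changing $O(m^{2/3})$ letters we may assume that each letter occurs exactly $m$ times.

Let $W_i$ be $Z$ followed by $3i$ copies of the letter $i$.
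The number $Q_{ij}=m+3i\delta_{ij}$ of occurrences of $j$ in $W_i$ is symmetric in $i$ and $j$.
Take $Q_{ij}$ vertices for $A_i\cap B_j$, one for each $A_*\cap B_j$, and one for each $B_*\cap A_i$.
Order the vertices of $A_i$, and those of $B_i$, so as to spell $W_i$.
Order those of $A_*$ and $B_*$ by their indices.
Let $Y$ be the union of all the $I_v$, and take $k_0=0$ and $\rho=1$.

Condition (A1) holds once $m>12P$.
For $0<r<|W_i|$, two positions of $Z$ that are at cyclic distance $r$ in $W_i$ are at distance $r$ or $|W_i|-r$ in $Z$.
So the shift by $r$ preserves the letter at no more than $m+O(m^{2/3})$ positions of $W_i$.
This gives (A2) for large $m$.

For (A3) use the condition that both stars are coprime.
Initially the words of $A_*$ and $B_*$ have length $K$, and those of $A_i$ and $B_i$ have length $1+Km+3i$, so the condition holds.
A stage in the first star keeps that star coprime.
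It does not change the length $b$ of the word of $B_*$, because $B_*$ does not meet $A_*$.
A step acts on the vector of lengths of the curves by an integer matrix of determinant $1$.
Take $N$ to be a large multiple of the order of this matrix modulo $b$, and $p$ to be a multiple of $b$ in the required range.
Then the stage changes no length modulo $b$, so the second star stays coprime.
Stages in the second star are handled symmetrically.
\end{proof}

\begin{proposition}
\label{prop:smallGrid}
The grid $V=\{1,2,3\}$ with $\rr=(1\,2)$, $\uu=(1\,3)$ and $Y=I_1$ is admissible with $K=2$ and some positive constant.
For any positive weights, $T$ either reverses the order of four intervals or exchanges at most three.
\end{proposition}
\begin{proof}
The rows are $A_*=A_1=\{1,2\}$ and $A_2=\{3\}$, and the columns are $B_*=B_1=\{1,3\}$ and $B_2=\{2\}$.
We have $W_1=21$ and $W_2=1$.
Condition (A1) holds with $\rho=1/3$ and $k_0$ large.
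By induction $W_i^k$ is made of $n_1$ copies of $W_1$ and $n_2$ copies of $W_2$, with $|n_1-n_2|=1$.
Its two letters occur $n_1$ and $n_1+n_2$ times, and these numbers are coprime.
So no non-trivial cyclic shift fixes $W_i^{k_0}$, and (A2) holds for some $\kappa_1>0$.

For (A3) use the condition that the star about to be used is coprime.
It holds initially, as the word of $A_*$ has length $1$.
Consider a stage in the first star, and write $\ell,g_1,g_2$ for the lengths $\ell_N,|C_1^N|,|C_2^N|$.
At the end of the stage the words of $B_1$ and $A_1$ have lengths $g_1$ and $\ell+p(g_1+g_2)$.
Both curves belong to the second star, so it suffices that $\ell+pg_2$ be coprime to $g_1$.
Since $\gcd(\ell,g_1,g_2)=1$, this excludes at most one residue class of $p$ modulo each of the $w$ primes dividing $g_1$.
By inclusion--exclusion, any $X$ consecutive integers contain at least $X2^{-w}-2^w$ allowed values of $p$.
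As $4^w=g_1^{o(1)}$, there is one in $[\sqrt{h_N},2\sqrt{h_N}]$ for all large $N$.
The second star is symmetric.

Finally, following the excursions through $I_3$ and $I_2$ shows that the first return map to $I_1$ is
\[
x\mapsto
\begin{cases}
a_1+\big((x+a_3)\bmod b_1\big) & 0\le x<b_1\\
(x-b_1-b_2)\bmod a_1 & b_1\le x<a_1+b_1.
\end{cases}
\]
It rotates each of two intervals and then interchanges them.
If both rotations are non-trivial, this reverses the order of four intervals.
\end{proof}

\section{Proof of main theorem}
\label{sec:proof}

Both parts of Theorem~\ref{thm:mainTheorem} come from the following result.

\begin{theorem}
\label{thm:criterion}
Suppose a grid is admissible with constant $\kappa_1$, and define $\kappa_2$ by \eqref{eqn:kappaTwo}.
There are positive weights for which $T$ is $\kappa$-mixing with
\[
\kappa=\kappa_2\big(1-\sqrt{1-\kappa_2}\big).
\]
\end{theorem}

In Proposition~\ref{prop:largeGrid} we have $\tau\to1$ and $\kappa_1\to1$ as $K\to\infty$, so $\kappa\to1$.
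This gives the first part of Theorem~\ref{thm:mainTheorem}.
Proposition~\ref{prop:smallGrid} gives the second, since a partially mixing map is topologically mixing and so cannot be an exchange of at most three intervals~\cite{BC13}.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
We choose the parameters $N_s,p_s$ of stage $s=1,2,\dots$ inductively, as (A3) allows.
Write $H_s$ for the value of $h_{N_s}$ in stage $s$, and put $L_s=p_sH_s$ and $L_0=1$.
Since $\sqrt{H_s}\le p_s\le2\sqrt{H_s}$, we can take $N_s>k_0$ so large that the following hold.
\begin{enumerate}
\item[(a)] $p_s\ge s$, $H_s\ge2sL_{s-1}$ and $4p_sc\le H_s$, where $c$ is the largest residue in stage $s$.
\item[(b)] After the $N_s$ steps, the word of every edge has length at most $3H_s$.
\item[(c)] The conclusions of Lemma~\ref{lem:independence} hold with $N=N_s$, $\epsilon=1/s$ and some $M\le p_s/s$, for all unions of the floors present at the start of stage $s$.
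\end{enumerate}
For (b), note that $h_{k+1}\ge2h_k$ and that the step from $k$ to $k+1$ lengthens each edge by at most $h_{k+1}$.
Every curve is twisted infinitely often, so Section~\ref{sec:twists} provides weights and a map $T$.

Below we identify an orbit of $T$ with $\mathbb{Z}$.
Implied constants depend only on the grid and on $k_0$.
The notation $o(1)$ refers to $s\to\infty$, and is uniform over orbits and shifts.

\emph{Runs.}
Say stage $s$ uses the first star; the other case is symmetric.
Its final twists append $(C_j^{N_s})^{p_s}$, up to a cyclic shift of the period, to the word of each horizontal edge that ends on $B_j$.
Call each such appended word an \define{$s$-run}, and give its floors the \define{$s$-colour} $j$.
Give all other floors the $s$-colour $0$.
By (a), an $s$-run has length between $L_s$ and $L_s+H_s$.

We claim that, along every orbit, the gaps between consecutive $s$-runs have length $O(H_s)$.
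Consider the path of the orbit at the end of stage $s$, and a part of it in which no edge carries a run.
Every row meets some $B_j$, so this part has fewer than $|V|$ consecutive horizontal edges.
Every edge of $A_*$ carries a run, so after its first vertical edge it must continue vertically until it reaches some $A_i$.
That takes at most $|V|$ edges.
The next stage begins with twists along the $A_i$, so the path then makes a circuit of $A_i$, and this circuit carries a run.
Thus the part has at most $3|V|$ edges, and the claim follows from (b).
In particular the $s$-runs have density $1-o(1)$ along every orbit.

\emph{Contrast.}
Consider the words $C_i^k$ of stage $s+1$, with their $s$-colours.
The word $C_i^{k_0}$ is obtained from $W_i^{k_0}$ by replacing each letter with an $s$-run of that colour and inserting $O(1)$ words of colour $0$, each of length $O(H_s)=o(L_s)$.
Hence $|C_i^{k_0}|/L_s=|W_i^{k_0}|+o(1)$.
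Also, for $0\le n\le|C_i^{k_0}|$, the contrast of $C_i^{k_0}$ at $n$ is within $o(1)$ of that of $W_i^{k_0}$ at $n/L_s$.
The inequality $\ell_{k_0}\le h_{k_0}$ follows from \eqref{eqn:heights} if $k_0\ge1$, and from $\ell_0=O(H_s)$ if $k_0=0$.
So (A1) and (A2) show that, for large $s$, Proposition~\ref{prop:contrast} applies to stage $s+1$ with $\delta=\rho L_s$.
We conclude that the residues of stage $s+1$ are $2\rho L_s$-separated, and that the period $C$ of any $(s+1)$-run satisfies
\begin{equation}
\label{eqn:topContrast}
D_C(n)\ge\kappa_2\qquad\text{whenever }\operatorname{dist}(n,|C|\mathbb{Z})\ge\rho L_s.
\end{equation}

This has two consequences for the sequence of $s$-runs along an orbit.
\begin{enumerate}
\item[(i)] The runs followed by a run of a different colour have lower frequency at least $\kappa_2-o(1)$.
\item[(ii)] The runs of any one colour have upper frequency at most $\sqrt{1-\kappa_2}+o(1)$.
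\end{enumerate}
For both, recall that the orbit consists of $(s+1)$-runs apart from a set of upper density $o(1)$.
For (i), apply \eqref{eqn:topContrast} with $n=L_s$, and note that if a run is followed by one of the same colour then the shift by $L_s$ preserves the colour of all but $o(L_s)$ of its positions.
For (ii), let $\phi_j$ be the frequency of colour $j$ in $C$.
The mean of $D_C$ over all shifts is $1-\sum_j\phi_j^2$, and by \eqref{eqn:topContrast} and (a) it is at least $\kappa_2-o(1)$.

\emph{Overlaps.}
Let $U,U'$ be unions of the floors present at the start of some stage, with indicator functions $f,f'$, and let $s$ be large.
Since the $s$-runs have density $1-o(1)$ along every orbit, (c) shows that the numbers $\bar f,\bar f'$ for stage $s$ are within $o(1)$ of $\mu(U),\mu(U')$.

Fix an orbit $(T^tx)$ and a shift $n$.
An \define{$s$-overlap} is a non-empty interval $J=R\cap(R'-n)$, where $R,R'\subset\mathbb{Z}$ are $s$-runs of different colours.
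The residues of stage $s$ are distinct, so (c) gives
\begin{equation}
\label{eqn:overlap}
\sum_{t\in J}f(T^tx)f'(T^{t+n}x)=|J|\,\mu(U)\mu(U')+o(1)\big(|J|+L_s\big).
\end{equation}
Each overlap begins at the left end of some $R$ or some $R'-n$, so an interval of length $m$ meets at most $2m/L_s+O(1)$ overlaps.
The errors in \eqref{eqn:overlap} therefore add up to $o(1)$ per unit length.

\emph{Conclusion.}
Let $n$ be large, and take $s$ with $\rho L_s\le n<\rho L_{s+1}$.
Put $\xi=n/L_{s+1}\le1$.
Let $G_1$ be the union of the $(s+1)$-overlaps.
Let $G_2$ be the union of the $s$-overlaps $R\cap(R'-n)$ for which $R$ and $R'$ lie in the same $(s+1)$-run.
These two sets are disjoint.

If an $(s+1)$-run is followed by one of a different colour, the two form an overlap of length at least $n-o(L_{s+1})$.
By (i), applied to $s+1$, the lower density of $G_1$ is at least $\xi\kappa_2-o(1)$.

By Lemma~\ref{lem:oneBad} with $Q=p_{s+1}$ and $\delta=\rho L_s$, the condition in \eqref{eqn:topContrast} holds for the periods of all $(s+1)$-runs, except perhaps those of one colour.
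Take a run of any other colour.
The $t$ such that $t$ and $t+n$ both lie in it contain whole periods of total length at least $L_{s+1}-n-2H_{s+1}$.
For a proportion at least $\kappa_2$ of these $t$, the $s$-colours of $t$ and $t+n$ differ.
Every $s$-run is contained in or disjoint from each $(s+1)$-run, so such a $t$ belongs to $G_2$ unless $t$ or $t+n$ has $s$-colour $0$.
That exception has upper density $o(1)$.
By (ii), applied to $s+1$, the lower density of $G_2$ is at least
\[
(1-\xi)\,\kappa_2\big(1-\sqrt{1-\kappa_2}\big)-o(1)=(1-\xi)\kappa-o(1).
\]

As $\kappa_2\ge\kappa$, the set $G_1\cup G_2$ has lower density at least $\kappa-o(1)$.
Sum \eqref{eqn:overlap} over the overlaps that make up this set, and discard the remaining terms, which are non-negative.
We get
\[
\liminf_{m\to\infty}\frac1m\sum_{t=0}^{m-1}f(T^tx)f'(T^{t+n}x)\ge\kappa\,\mu(U)\mu(U')-o(1)
\]
for every $x$.
Integrating and using Fatou's lemma gives the same lower bound for $\mu(U\cap T^{-n}U')$.
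Since $s\to\infty$ as $n\to\infty$, this proves \eqref{eqn:kappaMixing} for unions of floors.
Every measurable set can be approximated in measure by such unions, and the error this introduces in $\mu(U\cap T^{-n}U')$ is uniform in $n$.
So \eqref{eqn:kappaMixing} holds for all measurable sets.
\end{proof}

\end{document}
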